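\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\bfs{\boldsymbol}\def\pa{\partial}\def\ti{\tilde}\def\ve{\varepsilon}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\S{\mathbb S}\def\CC{\mathcal C}
\def\P{\mathbf P}\def\E{\mathbf E}\def\PP{\mathcal P}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}\newtheorem*{eg*}{Example}
\theoremstyle{remark}\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Coulomb gas formulas for annulus SLE]{Coulomb gas formulas for the partition functions of annulus SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\kappa\in(0,4]$ we compute the total mass of SLE$(\kappa)$ in an annulus, as defined through the Brownian loop measure. We treat any number of crossing curves with prescribed winding, and one curve with both ends on the same boundary circle. The answers are Coulomb gas integrals of theta functions over contours of Hankel type. They give the large-modulus asymptotics of the $n$-curve partition function with its exact constant, and the probability that SLE$(8/3)$ avoids a disc.
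\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a simply connected domain, SLE is determined by conformal invariance and the domain Markov property, and its partition function is a power of the boundary Poisson kernel. In an annulus these two principles leave a drift undetermined. For $\kappa\le4$, Zhan \cite{Zhan15} singled out a reversible process by solving a parabolic equation, the \emph{null-vector equation}, with a Feynman--Kac formula. Lawler \cite{Lawler} reached the same process by weighting chordal SLE with the Brownian loop measure. The total mass of Lawler's measure is the \emph{annulus SLE partition function}. The construction was extended to several curves in \cite{Zhan12,JL}.

Byun, Kang and Tak \cite[Theorem E]{BKT} found explicit solutions of the null-vector equation for every $\kappa>0$, by integrating a screening charge over a Pochhammer contour. The solution space is infinite-dimensional, so the equation alone does not tell which solution is the partition function. Moreover, for $\kappa\le4$ their theorem gives real non-trivial solutions, whereas an SLE drift requires a positive one. Their field theory was carried to higher connectivity in \cite{ABK}.

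To our knowledge the partition function itself has been computed only at special values of $\kappa$; see \cite{Zhan15,BKT} for $\kappa=2,4$ and \cite{AB} for $\kappa=4$. Recently Huang, Liu and Wu \cite{HLW} computed it for $n$ crossing curves at $\kappa=4$, and made a conjecture on its large-modulus behavior for $\kappa\le 4$ and $n\ge2$. That behavior was known for $n=1$ with an unspecified constant \cite[Theorem 7.6]{Lawler}, and up to bounded factors for $n=2$ \cite{JL}. For $\kappa=8/3$, Bauer \cite{Bauer} studied the one-curve problem through its differential equation and its thin-annulus asymptotics.

In this paper we compute the partition function for all $\kappa\in(0,4]$, which is the whole range of Lawler's definition. We do so for $n$ crossing curves (Theorem~\ref{A}) and for one chordal curve (Theorem~\ref{B}), and we deduce the large-modulus asymptotics for every $n$ (Theorem~\ref{C}). The main new ingredient is a family of Hankel-type screening contours, together with an exact identity that moves them between the two boundary circles.

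Several ideas come from earlier work. The integrands are those of \cite{BKT}, and integrals of this kind for elliptic heat equations go back to Felder and Varchenko \cite{FV}. The two-term shape of Theorem~\ref{A} was suggested by Felder's resolution \cite{Felder} and Cardy's annulus formula \cite{Cardy}. The Feynman--Kac description in Subsection~\ref{sub:FK} is due to Zhan and Lawler. The plan of following one curve to its end, and so reducing to a simply connected domain, is used for $\kappa=4$ in \cite{HLW}.

\section{Main results}

\subsection{Notation}
We fix $\kappa\in(0,4]$ and put
\[
g=\frac4\kappa,\qquad h=\frac{3g-2}4,\qquad c=h(3\kappa-8)=1-\frac{6(g-1)^2}g,\qquad K=\frac{\Gamma(g)^2}{\Gamma(2g-1)}.
\]
Let $\S_r=\{0<\Im z<r\}$ and $\CC_r=\S_r/2\pi\Z$, and write
\[
k=\frac{\pi}{2r},\qquad \varrho=\varrho(r)=e^{-2\pi^2/r},\qquad \Pi=\Pi(r)=\prod_{j\ge1}(1-\varrho^j).
\]
The theta functions are
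\[
\Theta(z)=\frac1i\sum_{j\in\Z}(-1)^je^{-r(j+\frac12)^2+i(j+\frac12)z},\qquad
\Theta_I(z)=\sum_{j\in\Z}(-1)^je^{-rj^2+ijz}.
\]
We set $\theta=\Theta/\Theta'(0)$, $\theta_I=\Theta_I/\Theta'(0)$, $H=2\theta'/\theta$ and $H_I=2\theta_I'/\theta_I$. A tilde on $\theta$ or $\theta_I$ means multiplication by $e^{z^2/4r}$. Finally,
\[
b(r)=\pa_r\log\Theta'(0),\qquad C(r)=\frac{2h+c}3\,b(r)+\frac c{2r}.
\]
Marked points satisfy $p_1<\dots<p_n<p_1+2\pi$ and are extended by $p_{j+n}=p_j+2\pi$; the same holds for $\bfs q$. We write $-\bfs p=(-p_n,\dots,-p_1)$.

\subsection{Basic setup}
For a simply connected $D$, let $\mu_D(p,z)$ be chordal SLE$(\kappa)$ with total mass $\PP_D(p,z)^h$. Here $\PP_D$ is the boundary Poisson kernel, equal to $(p-z)^{-2}$ in the half-plane. For $p\in\R$ and $z\in\pa\S_r$, a \emph{test domain} is a simply connected $D\subset\S_r$ that embeds in $\CC_r$ and agrees with $\S_r$ near $p$ and $z$. Annulus SLE \cite{Lawler} is the measure $\mu(p,z)$, carried by curves lying in some test domain, such that
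\begin{equation}\label{def}
\bfs 1_{\{\gamma\subset D\}}\,d\mu(p,z)=e^{-\frac c2m(\gamma,\,\CC_r\setminus D)}\,d\mu_D(p,z)
\end{equation}
for every test domain. Here $m(\cdot,\cdot)$ is the Brownian loop measure of the loops in $\CC_r$ that meet both sets. The choice of the lift $z$ fixes the winding. For $0<x<2\pi$, let $Z^{\rm ch}(r,x)$ be the total mass of $\mu(0,x)$.

Following \cite{JL}, let $Z_n(r;\bfs p,\bfs q)$ be the total mass of
\[
\bfs 1_{\{\text{the curves are disjoint in }\CC_r\}}\exp\Big(\frac c2\sum_{j=2}^nm(\gamma_j,\gamma_1\cup\dots\cup\gamma_{j-1})\Big)\prod_{j=1}^nd\mu(p_j,q_j+ir)(\gamma_j).
\]
In the coordinate $e^{iz}$ of the round annulus this mass is multiplied by $e^{nhr}$. The same formula defines a conformally covariant function $Z_D$ in a simply connected domain, and $Z_D$ is continuous in the marked points \cite{PW}. If $D_\gamma$ is the region between $\gamma$ and $\gamma+2\pi$, then \cite[\S2.3]{JL}
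\begin{equation}\label{cascade}
Z_n(r;\bfs p,\bfs q)=\int Z_{D_\gamma}(p_2,\dots,p_n;q_2,\dots,q_n)\,d\mu(p_1,q_1+ir)(\gamma).
\end{equation}
The analogous recursion holds for $Z_D$. By induction and monotonicity of $\PP_D$, it shows that $Z_D$ is at most the product of the factors $\PP_D^h$ of its curves.

The null-vector equations in the crossing and chordal cases are
\begin{align}
\pa_rZ&=\frac\kappa2\pa_{p_1}^2Z+\sum_{j=2}^n\big(H(p_j-p_1)\pa_{p_j}+hH'(p_j-p_1)\big)Z\notag\\
&\qquad+\sum_{j=1}^n\big(H_I(q_j-p_1)\pa_{q_j}+hH_I'(q_j-p_1)\big)Z+C(r)Z,\label{BPZ}\\
\pa_rZ&=\frac\kappa2Z''+HZ'+hH'Z+C(r)Z.\label{BPZch}
\end{align}

We now define the screening integral. Let $\omega_j(\zeta)$ be the analytic continuation of $\prod_{i=1}^n|\theta(\zeta-p_i)|^{-g}$ from $(p_{j-1},p_j)$ to the strip $|\Im\zeta|<2r$, slit along the rest of $\R$. For $\Re\zeta_1<\dots<\Re\zeta_n<\Re\zeta_1+2\pi$ and $|\Im\zeta_j|\le r$, put
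\[
W=\prod_{i<j}\big(\theta(p_j-p_i)\theta(q_j-q_i)\big)^{\frac g2}\theta(\zeta_j-\zeta_i)^{2g}\prod_{i,j}\theta_I(p_i-q_j)^{\frac g2}\theta_I(\zeta_i-q_j)^{-g}\prod_j\omega_j(\zeta_j)
\]
and $y=\sum_j(2\zeta_j-p_j-q_j)$. All indices run from $1$ to $n$, and the displayed powers are positive for real arguments.

Choose $\tau_j\in(p_{j-1},p_j)$ with $\tau_{j+n}=\tau_j+2\pi$. Choose also a continuous, piecewise linear, $2\pi$-periodic function $\ve:\R\to[0,r)$ that vanishes exactly at the $\tau_j$. With $\zeta_j=t_j+i\sigma_j\ve(t_j)$, define
\begin{equation}\label{T}
T[u](\bfs p,\bfs q)=\sum_{\bfs\sigma\in\{\pm1\}^n}\frac{\sigma_1\cdots\sigma_n}{(2\pi i)^n}\int_{\substack{t_j>\tau_j\\ t_1<\dots<t_n<t_1+2\pi}}W\,u(r,y)\,d\zeta_1\cdots d\zeta_n.
\end{equation}
Thus $\zeta_j$ runs over a Hankel contour around $[p_j,\infty)$, and the variables are kept in cyclic order. On the slit, $\omega_j$ is taken from the side $\sigma_j$. We use this with the Gaussians
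\[
u_\pm(r,y)=\exp\frac{\mu_-^2-(y+\mu_\pm)^2}{2\kappa r},\qquad \mu_\pm=2\pi\pm\frac{\pi\kappa}2 .
\]
Since $W$ is bounded on the contour, the integrals converge absolutely.

\subsection{Statement of main results}

\begin{mainthm}\label{A}
For all $\kappa\in(0,4]$, $n\ge1$, $r>0$ and all $\bfs p,\bfs q$,
\begin{equation}\label{main}
Z_n(r;\bfs p,\bfs q)=K^n\,\Pi^{c-1}\Big(T[u_-](\bfs p,\bfs q)-(-1)^n\,T[u_+](-\bfs q,-\bfs p)\Big).
\end{equation}
\end{mainthm}

\begin{eg*}[One crossing curve]
Zhan's Feynman--Kac solution, in Lawler's normalization, is
\[
Z_1(r;0,x)=\frac{K\,\Pi^{c-1}}{2\pi i}\,\theta_I(x)^{\frac g2}\int\theta(-\zeta)^{-g}\,\theta_I(\zeta-x)^{-g}\,(u_-+u_+)(r,2\zeta-x)\,d\zeta .
\]
The contour goes clockwise around $[0,\infty)$ and stays close to it.
\end{eg*}

In the chordal case, let $\mathcal H$ come from $+\infty$ below $\R$, cross $\R$ once in $(0,x)$, and return to $+\infty$ above $\R$, with $|\Im\zeta|\le r$. For real $\lambda\ge g-1$ put
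\[
I_\lambda(r,x)=\frac{K}{2\pi i}\,\ti\theta(x)^{\frac g2}\int_{\mathcal H}\big(\ti\theta(\zeta)\ti\theta(x-\zeta)\big)^{-g}e^{-\lambda k(2\zeta-x)}\,d\zeta,
\]
where the integrand is positive on $(0,x)$.

\begin{mainthm}\label{B}
Let $\kappa\in(0,4]$ and $\lambda_m=\sqrt{(g-1)^2+4gm}$. For each real $m\ge0$, the function $\Psi_m=\Pi^{c-1}\varrho^mI_{\lambda_m}$ is a strictly positive solution of \eqref{BPZch} on $(0,\infty)\times(0,2\pi)$. Moreover,
\[
Z^{\rm ch}=\sum_{m=0}^\infty a_m\Psi_m,\qquad\text{where}\quad\sum_{m=0}^\infty a_m\varrho^m=\prod_{j\ge1}(1-\varrho^j)^{1-c}.
\]
\end{mainthm}

\begin{eg*}[SLE$(8/3)$ avoiding a disc]
Take $\kappa=8/3$, so that $c=0$. By the restriction property and Euler's pentagonal number theorem, SLE$(8/3)$ from $1$ to $e^{ix}$ in the unit disc avoids $\{|z|\le e^{-r}\}$ with probability
\[
\frac{(2\sin\frac x2)^{5/4}}{\Pi(r)}\sum_{j\in\Z}(-1)^j\varrho^{\,j(3j-1)/2}\Big(I_{|3j-\frac12|}(r,x)+I_{|3j-\frac12|}(r,2\pi-x)\Big).
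\]
This is the quantity studied in \cite{Bauer}.
\end{eg*}

Write $\Delta(\bfs p)=\prod_{i<j}(2\sin\frac{p_j-p_i}2)^{2/\kappa}$ and $Y=\sum_j(p_j-q_j)$.

\begin{mainthm}\label{C}
As $r\to\infty$, uniformly in $\bfs p$ and $\bfs q$,
\[
Z_n(r;\bfs p,\bfs q)=\Big(\frac r\pi\Big)^{\frac{c-1}2}e^{-\alpha_nr}\Delta(\bfs p)\Delta(\bfs q)\Big(C_ne^{-Y^2/2\kappa r}+O\big(r^{-1}e^{-|Y|/\sqrt r}\big)\Big),
\]
where
\[
\alpha_n=\frac{4n^2-(4-\kappa)^2}{8\kappa},\qquad C_n=g^{1-n}\Big(\frac{\Gamma(g)}{\Gamma(2g-1)}\Big)^n\,\frac{\Gamma(ng/2)^2}{\Gamma(n/2)^2}.
\]
Consequently, the sum over all windings satisfies
\[
\sum_{l\in\Z}Z_n(r;\bfs p,\bfs q+2\pi l)=\frac{C_n}n\sqrt{\frac\kappa2}\,\Big(\frac r\pi\Big)^{\frac c2}e^{-\alpha_nr}\Delta(\bfs p)\Delta(\bfs q)\big(1+O(r^{-1})\big).
\]
\end{mainthm}

For $\kappa=2$ and $n=1$ the leading term is $1/(2r)$, in agreement with the Poisson kernel of $\CC_r$.

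\begin{rmk*}
We do not treat link patterns with several curves of which at least one is chordal.
\end{rmk*}

\subsection{Organization of the paper}
Let $G_n$ denote the right-hand side of \eqref{main}, and put $G_0=1$. In Section~\ref{S3} we show that $G_n$ solves \eqref{BPZ} and derive other contour representations of it. Section~\ref{S4} uses them to estimate $G_n$ in thin annuli. Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{S5}, and Theorem~\ref{C} in Section~\ref{S6}.

\section{Screening contours}\label{S3}

\subsection{Special functions}
Jacobi's imaginary transformation gives $\Theta'(0)=(\pi/r)^{3/2}\varrho^{1/8}\Pi^3$ and
\begin{equation}\label{prod}
\begin{split}
\ti\theta(z)&=\frac{\sinh kz}k\prod_{j\ge1}\frac{(1-\varrho^je^{2kz})(1-\varrho^je^{-2kz})}{(1-\varrho^j)^2},\\
\ti\theta_I(z)&=\frac{\cosh kz}k\prod_{j\ge1}\frac{(1+\varrho^je^{2kz})(1+\varrho^je^{-2kz})}{(1-\varrho^j)^2}.
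\end{split}
\end{equation}
In particular $\ti\theta(z+ir)=i\ti\theta_I(z)$, and both functions change sign under $z\mapsto z+2ir$.

Consider points $z_\alpha$ with integer charges $e_\alpha$ of sum zero, and let $y=-\sum e_\alpha z_\alpha$. Each point is labelled \emph{lower} or \emph{upper}. Let $\theta_{\alpha\beta}$ be $\theta(z_\alpha-z_\beta)$ if the labels agree and $\theta_I(z_\alpha-z_\beta)$ otherwise, and define $H_{\alpha\beta}$ in the same way. Put
\[
W=\prod_{\alpha<\beta}\theta_{\alpha\beta}^{\,ge_\alpha e_\beta/2},
\]
and let $\ti W$ be the same product with tildes. Neutrality gives $W=\ti We^{gy^2/8r}$. The function $W$ in \eqref{T} has lower charges $1$ at the $p_j$, upper charges $1$ at the $q_j$, and lower charges $-2$ at the $\zeta_j$. We write
\[
\Phi:=Wu_-=\ti We^{-(g-1)ky}.
\]

The next lemma is a form of the null-vector equation of \cite{BKT}.

\begin{lem}\label{null}
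Suppose $e_1=1$ and $\pa_ru=\frac\kappa2\pa_y^2u$. Then $F=Wu(r,y)$ satisfies
\[
\pa_rF=\frac\kappa2\pa_1^2F+\sum_{\alpha>1}\big(H_{\alpha1}\pa_\alpha+h(e_\alpha)H'_{\alpha1}\big)F+\frac g2bF,\qquad h(e)=\frac g4e^2+\frac{g-1}2e.
\]
\end{lem}

\begin{proof}
Let $\ell=H/2$ and $d=\ell'+\ell^2$, with the same subscripts. The heat equation for $\Theta$ and $\Theta_I$ gives $\pa_r\log\theta_{\alpha\beta}=d_{\alpha\beta}-b$. The addition formula for the Weierstrass zeta function gives, for any labels,
\[
2\ell_{1\alpha}\ell_{1\beta}-2(\ell_{1\alpha}-\ell_{1\beta})\ell_{\alpha\beta}=d_{1\alpha}+d_{1\beta}+d_{\alpha\beta}-b.
\]
In the asserted equation the terms with $\pa_yu$ cancel, and the term with $\pa_y^2u$ matches $\pa_ru$. The rest of the right-hand side, divided by $F$, is
\[
\sum_{\alpha>1}\Big(\frac g2e_\alpha^2+ge_\alpha\Big)d_{1\alpha}+\frac g2\sum_{1<\alpha<\beta}e_\alpha e_\beta(d_{1\alpha}+d_{1\beta}+d_{\alpha\beta}-b)+\frac g2b.
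\]
Since $\sum_{\alpha>1}e_\alpha=-1$, this equals $\pa_r\log W$.
\end{proof}

\begin{lem}\label{size}
Let $r\le r_0$ and $|\Im z_\alpha|\le r$. Let $\delta_{\alpha\beta}$ be the minimum of $1$ and $k$ times the distance from $z_\alpha-z_\beta$ to the zeros of the corresponding theta function. Then
\[
\big|\ti We^{-(g-1)ky}\big|\le \mathrm{const}\cdot k^{\frac g4\sum e_\alpha^2}\prod_{\alpha<\beta}\delta_{\alpha\beta}^{\,ge_\alpha e_\beta/2}\cdot\min\Big(e^{-2hk\Re y},\ \varrho\,e^{(2h+2)k(4\pi+\Re y)}\Big).
\]
\end{lem}

\begin{proof}
Let $x_\alpha=\Re z_\alpha$ and $N_\alpha(t)=\lfloor(t-x_\alpha)/2\pi\rfloor$. By \eqref{prod}, $|\ti\theta_{\alpha\beta}|\asymp k^{-1}\delta_{\alpha\beta}e^{k\Lambda(x_\alpha-x_\beta)}$, where
\[
\Lambda(x_\alpha-x_\beta)=|x_\alpha-x_\beta|+2\sum_{j\ge1}(|x_\alpha-x_\beta|-2\pi j)_+=\int_0^{2\pi}(N_\alpha-N_\beta)^2dt.
\]
Put $N=\sum e_\alpha N_\alpha$. By neutrality $\sum_{\alpha<\beta}e_\alpha e_\beta(N_\alpha-N_\beta)^2=-N^2$, and $\int_0^{2\pi}N\,dt=\Re y$. So the exponential factors multiply to
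\[
\exp\Big(-\frac k2\int_0^{2\pi}\big(gN^2+2(g-1)N\big)dt\Big).
\]
As $N$ is an integer, we have $N^2\ge N$ and $(N+2)^2\ge-(N+2)$. Hence the integrand is at least $4hN$, and also at least $4-(4h+4)(N+2)$.
\end{proof}

\subsection{Contours with nodes on both sides}
A \emph{profile} is a continuous, piecewise linear, $2\pi$-periodic function $\ve:\R\to[0,r]$ with $\ve(p_j)>0$ and $\ve(q_j)<r$ for all $j$. A \emph{$p$-node of index $j$} is a point of $(p_{j-1},p_j)$ where $\ve=0$. A \emph{$q$-node of index $j$} is a point of $(q_{j-1},q_j)$ where $\ve=r$.

Let $\chi_j$ be step functions with $\chi_{j+n}(t+2\pi)=\chi_j(t)$, such that $\chi_j$ jumps only at nodes of index $j$. With $\zeta_j=t_j+i\sigma_j\ve(t_j)$, define the multilinear \emph{bracket}
\[
\langle\chi_1,\dots,\chi_n\rangle=\sum_{\bfs\sigma}\int_{t_1<\dots<t_n<t_1+2\pi}\Phi\prod_{j=1}^n\chi_j(t_j)\,\frac{\sigma_j\,d\zeta_j}{2\pi i}.
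\]
When all jumps are at $p$-nodes, we also allow $\Phi$ to be replaced by $Wu$, with $u$ a Gaussian or a convergent exponential.

Since $\theta(2\pi-z)=\theta(z)$, the bracket is invariant under the simultaneous relabelling $j\mapsto j+1$, where $\zeta_{n+1}=\zeta_1+2\pi$. With $\kappa=4/g$, it is holomorphic in $g$ near $(0,\infty)$. We may therefore prove an identity between brackets on any convenient interval of $g$.

Let $P(t)=\max\{i:p_i<t\}$ and $Q(t)=\max\{i:q_i<t\}$, and put
\[
m_j^p=P(t_j)-j+1,\qquad m_j^q=Q(t_j)-j+1.
\]

\begin{lem}\label{phase}
\begin{enumerate}
\item[(a)] The ratio of $\Phi|_{\sigma_j=1}$ to $\Phi|_{\sigma_j=-1}$ is $e^{2\pi igm_j^p}$ if $\ve(t_j)=0$, and $e^{-2\pi igm_j^q}$ if $\ve(t_j)=r$.
\item[(b)] If $\ve(t_j)=0$ for all $j$, then $\sum_{\bfs\sigma}\sigma_1\cdots\sigma_n\Phi=|\Phi|\prod_j2i\sin(\pi gm_j^p)$. If $\ve(t_j)=r$ for all $j$, the same holds with $m_j^q$.
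\item[(c)] On the face $t_j=t_{j+1}$, the value of $\Phi$ is unchanged when $\sigma_j$ and $\sigma_{j+1}$ are exchanged.
\end{enumerate}
\end{lem}

\begin{proof}
The argument of $\omega_j(t_j\pm i0)$ is $\pm\pi gm_j^p$. This gives the statements about $\ve=0$.

For $\ve(t_j)=r$, the ratio in (a) is locally constant by antiperiodicity, so we may take the other $\zeta_i$ real. By \eqref{prod}, the arguments of $\ti\theta$ and $\ti\theta_I$ increase by $(2l+1)\pi/2$ along the segment from $x\in(2\pi l,2\pi l+2\pi)$ to $x+ir$. Apart from the constant phases of the other $\omega_i$, the argument of $\Phi$ at $\zeta_j=t_j+ir$ is therefore
\[
\pi gm_j^p-\frac{\pi g}2(2P(t_j)-n)-\frac{\pi g}2(2Q(t_j)-n)+\pi g(2j-1-n)-\pi(g-1)=\pi-\pi gm_j^q.
\]
At $t_j-ir$ it is the opposite, which proves (a). If all variables are raised together, the fourth term is absent. Its sum over $j$ vanishes anyway, so (b) follows from (a).

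For (c), let $\zeta=t_j+i\ve(t_j)$. We have $\omega_{j+1}=e^{\mp i\pi g}\omega_j$ above and below $\R$, while $\theta(\zeta_{j+1}-\zeta_j)^{2g}$ has argument $\pm\pi g$ when $\sigma_{j+1}=-\sigma_j=\pm1$. So for both choices of opposite signs,
\[
\omega_j(\zeta_j)\,\omega_{j+1}(\zeta_{j+1})\,\theta(\zeta_{j+1}-\zeta_j)^{2g}=\omega_j(\zeta)\,\omega_j(\bar\zeta)\,|\theta(\zeta-\bar\zeta)|^{2g}.
\]
The remaining factors are symmetric in $\zeta_j$ and $\zeta_{j+1}$.
\end{proof}

\begin{lem}\label{stokes}
A bracket does not change when the profile and the jump points are deformed, provided the jump points remain distinct nodes of the same type and index. Moreover, $G_n$ satisfies \eqref{BPZ}.
\end{lem}

\begin{proof}
Take $g\ge1$, so that $\Phi$ is $C^1$ up to the faces. Let $V^\pm(t)$ be periodic Lipschitz functions that agree at the jump points. Write $V_j=V^{\sigma_j}(t_j)$ and $\zeta_j'=d\zeta_j/dt_j$. We claim that
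\begin{equation}\label{exact}
\sum_{\bfs\sigma}\int\prod_i\sigma_i\chi_i(t_i)\ \sum_j\pa_{t_j}\Big(V_j\,\Phi\prod_{i\ne j}\zeta_i'\Big)\,d\bfs t=0.
\end{equation}
Integrate by parts. At a jump of $\chi_j$, the terms $\sigma_j=\pm1$ cancel by Lemma~\ref{phase}(a), because the relevant $m_j$ is $0$ there. On the face $t_j=t_{j+1}$ the boundary term contains the factor $\Phi\cdot(V_j\zeta'_{j+1}-V_{j+1}\zeta_j')$. By Lemma~\ref{phase}(c) it is odd under the exchange of $\sigma_j$ and $\sigma_{j+1}$, so it sums to zero. Relabelling covers the face $t_n=t_1+2\pi$. This proves \eqref{exact}.

Parametrize a deformation so that the jumps occur at fixed parameter values. The derivative of the bracket is then \eqref{exact}, with $V^\pm$ the velocities of the two curves. This proves the first assertion.

For the second, note that $r^{-1/2}\varrho^{(1-c)/24}u_\pm$ solves the heat equation of Lemma~\ref{null}, and that $h(1)=h$, $h(-2)=1$. In the equation at $p_1$ the screening variables therefore contribute $\sum_j\pa_{\zeta_j}(H(\zeta_j-p_1)F)$. In the equation at $q_i$ they contribute the same with $H_I(\zeta_j-q_i)$. On the contour of \eqref{T} both sums integrate to zero by \eqref{exact}. The substitution $(\bfs p,\bfs q)\mapsto(-\bfs q,-\bfs p)$ turns the equation at $q_n$ into the one at $p_1$. Finally,
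\[
\frac g2b+\pa_r\log\big(r^{1/2}\varrho^{(c-1)/24}\Pi^{c-1}\big)=C(r).\qedhere
\]
\end{proof}

\subsection{Moving the contours between the two sides}
For $v\in\{p,q\}$ let $\bar v$ be the other letter. Given a $v$-node $\tau_j^v$ of index $j$, put $R_j^v=\bfs 1_{(\tau_j^v,\infty)}$ and $L_j^v=1-R_j^v$. We first check that
\begin{equation}\label{Gbr}
G_n=K^n\Pi^{c-1}\big(\langle R_1^p,\dots,R_n^p\rangle-\langle L_1^q,\dots,L_n^q\rangle\big).
\end{equation}
The first bracket is $T[u_-]$. For $g<1$ the singularities at the marked points are integrable. We may then flatten the profile to $\ve\equiv r$ in the second bracket and to $\ve\equiv0$ in $T[u_+]$, and apply Lemma~\ref{phase}(b). Substitute $t'_i=-t_{1-i}$, $p_i'=-q_{-i}$ and $q_i'=-p_{-i}$. On real parts this gives $y+\mu_-=-(y'+\mu_+)$, and it turns $m_{1-i}^q$ into $-m_i^p$. Hence the second bracket equals $(-1)^nT[u_+](-\bfs q,-\bfs p)$, which proves \eqref{Gbr}.

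Let $\bfs v=(v_j)$ be an $n$-periodic sequence in $\{p,q\}$. Let $J\subset\Z$ be non-empty and $n$-periodic, and suppose it contains every $j$ with $v_j\ne v_{j-1}$. We define two brackets, both with $\chi_j=1$ for $j\notin J$:
\[
\mathcal R(\bfs v,J)\ \text{ has }\chi_j=R_j^{v_j}\text{ for }j\in J,\qquad
\mathcal L(\bfs v,J)\ \text{ has }\chi_j=L_j^{\bar v_{j-1}}\text{ for }j\in J.
\]
In each of them we require the nodes to increase with $j\in J$. A bracket is \emph{defined} at $(\bfs p,\bfs q)$ if such nodes exist.

\begin{prop}\label{flip}
Whenever both brackets are defined,
\[
G_n=K^n\Pi^{c-1}\big(\mathcal R(\bfs v,J)-\mathcal L(\bfs v,J')\big).
\]
In addition, $T[u]$ is unchanged if the constraints $t_j>\tau_j$ are kept only for $j$ in a non-empty $n$-periodic set.
\end{prop}

\begin{proof}
The conditions on the marked points and nodes are strict linear inequalities. So each bracket is defined on a convex open set of $(\bfs p,\bfs q)$, and it does not depend on the nodes by Lemma~\ref{stokes}. It is real-analytic there, since the contour can be kept locally fixed. The convex set contains all \emph{separated} configurations, meaning those with $\max(p_{j-1},q_{j-1})<\min(p_j,q_j)$ for all $j$. It suffices to treat these. Fix both nodes of index $j$ in the gap between these two numbers.

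For $n\ge2$ we claim that
\begin{equation}\label{vanish}
\langle\dots,R_j^v,L_{j+1}^v,\dots\rangle=0,\qquad v\in\{p,q\},
\end{equation}
whatever the other entries. Take $g<1$. The variables $t_j<t_{j+1}$ lie in $(\tau_j^v,\tau_{j+1}^v)$, and no entry jumps inside this interval or its translates. So we may flatten $\ve$ there, to $0$ if $v=p$ and to $r$ if $v=q$. The interval contains exactly one marked point of type $v$. If $t_j$ is to its left, then $m_j^v=0$; otherwise $m_{j+1}^v=0$. In both cases the sum over the corresponding sign vanishes by Lemma~\ref{phase}(a). This proves \eqref{vanish}.

Since $1=R+L$, \eqref{vanish} lets us add to $J$ the successor of any of its elements, and to $J'$ the predecessor of any of its elements. This proves the last assertion and reduces the first to $J=J'=\Z$.

Put $\Lambda_j=R_j^p-R_j^q=L_j^q-L_j^p$. For either $v$, \eqref{vanish} gives
\[
\langle\dots,R_j^v,\Lambda_{j+1},\dots\rangle=\langle\dots,\Lambda_j,L_{j+1}^{\bar v},\dots\rangle .
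\]
Applying this $n-1$ times, we get
\[
\langle R_1^{v_1},\dots,R_{n-1}^{v_{n-1}},\Lambda_n\rangle=\langle\Lambda_1,L_2^{\bar v_1},\dots,L_n^{\bar v_{n-1}}\rangle .
\]
The two sides are the changes of $\mathcal R(\bfs v,\Z)$ and $\mathcal L(\bfs v,\Z)$ when $v_n=v_0$ is switched from $q$ to $p$. By relabelling, $\mathcal R-\mathcal L$ does not depend on $\bfs v$. For $\bfs v\equiv p$ we recover \eqref{Gbr}.
\end{proof}

\section{Thin annuli}\label{S4}

Let $S(r,x)$ be the Poisson kernel of $\S_r$. It equals $k^2/\cosh^2kx$ in the crossing case and $k^2/\sinh^2kx$ in the chordal case. Write $S_j=S(r,q_j-p_j)$, and let
\[
\mathfrak d=\min_{j=0,1}\big(\min(p_{j+1},q_{j+1})-\max(p_j,q_j)\big).
\]

\begin{prop}\label{thin}
\begin{enumerate}
\item[(a)] For $r\le r_0$ we have $|G_n|\le \mathrm{const}\cdot\prod_jS_j^h$, uniformly in $\bfs p,\bfs q$.
\item[(b)] As $\mathfrak d/r\to\infty$, uniformly,
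\[
G_n(r;\bfs p,\bfs q)=S_1^h\,G_{n-1}(r;p_2,\dots,p_n;q_2,\dots,q_n)+o\Big(\prod_jS_j^h\Big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
(a) Fix $\delta>0$ with $8n\delta r_0<2\pi$. Group the real numbers $p_j,q_j$ into \emph{clusters} by joining neighbors at distance less than $4\delta r$. Each cluster has diameter at most $8n\delta r$. Put $v_j=p$ if $p_j$ lies in a later cluster than $q_j$, and $v_j=q$ otherwise.

Fix a cluster $B$ and consider the indices with $\max(p_j,q_j)\in B$. They form a block with $v_j=p$ followed by a block with $v_j=q$; either block may be empty. If $j$ begins the $p$-block, then $p_j\in B$ and $p_{j-1}\notin B$. If $j$ begins the $q$-block, then $q_j\in B$ and $q_{j-1}\notin B$. Let $J$ consist of these first indices. We can place their nodes to the left of $B$, at distance $2\delta r$ for a $p$-node and $\delta r$ for a $q$-node. Take $\ve=r/2$ except within $\delta r/2$ of the nodes, and interpolate linearly.

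Then $\mathcal R(\bfs v,J)$ is defined. Its contour has bounded slope, stays at distance at least $\mathrm{const}\cdot r$ from the singularities, and satisfies $t_j>\max(p_j,q_j)-O(r)$. Since $3g/2=2h+1$, Lemma~\ref{size} gives
\begin{equation}\label{dom}
|\Phi|\le\mathrm{const}\cdot\prod_jk^{2h+1}e^{-2hk(2t_j-p_j-q_j)}.
\end{equation}
Integrating each $t_j$ separately, we get $|\mathcal R|\le\mathrm{const}\cdot\prod_jk^{2h}e^{-2hk|p_j-q_j|}\le\mathrm{const}\cdot\prod_jS_j^h$.

The rule defining $\bfs v$ is preserved by $(\bfs p,\bfs q)\mapsto(-\bfs q,-\bfs p)$. The mirror construction therefore defines $\mathcal L(\bfs v,J')$ with the same $\bfs v$ and with $t_j<\min(p_{j-1},q_{j-1})+O(r)$. We have $4\pi+\Re y=\sum_j(2t_j-p_{j-1}-q_{j-1})$. So the second bound of Lemma~\ref{size} gives $|\mathcal L|\le\mathrm{const}\cdot\varrho\prod_jS_j^h$. Now apply Proposition~\ref{flip}.

(b) Here $r\to0$, so $\Pi\to1$ and $\mathcal L$ is negligible. By \eqref{dom} we may also discard the part of $\mathcal R$ where $t_j>\max(p_j,q_j)+\mathfrak d/3$ for some $j$. In the remaining part, the points $p_1,q_1,\zeta_1$ form one neutral group and the other points form a second one. Each group is at distance at least $\mathfrak d/2$ from the other and from all translates. The ordering constraints between the groups are void, and the infinite products in \eqref{prod} are $1+o(1)$. Between the groups every theta function is $(1+o(1))e^{kz}/2k$ with $\Re z>0$. By neutrality these cross factors multiply to $1+o(1)$. The same truncation applies to each group alone, so
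\[
G_n=G_1G_{n-1}+o\Big(\prod_j S_j^h\Big).
\]

It also shows that, up to $o(S_1^h)$, $G_1$ is the integral in which $\ti\theta,\ti\theta_I$ are replaced by $k^{-1}\sinh kz$ and $k^{-1}\cosh kz$. We evaluate this integral for $\frac12<g<1$ by flattening the contour. By Lemma~\ref{phase}(b) the cases $v_1=p,q$ differ only by the exchange of $p_1$ and $q_1$. With $x=\pm(q_1-p_1)$ the integral is
\[
K\frac{\sin\pi g}\pi\,k^{\frac{3g}2}\cosh^{\frac g2}(kx)\int_0^\infty\frac{e^{-(g-1)k(2t-x)}\,dt}{\sinh^g(kt)\cosh^gk(t-x)}.
\]
Substitute $w=e^{-2kt}$ and use Euler's integral
\[
\int_0^1w^{2g-2}(1-w)^{-g}(1+e^{2kx}w)^{-g}dw=\frac{\Gamma(2g-1)\Gamma(1-g)}{\Gamma(g)}(1+e^{2kx})^{1-2g}.
\]
The result is $(k/\cosh kx)^{2h}=S_1^h$. By analytic continuation this holds for all $g>\frac12$.
\end{proof}

\begin{prop}\label{thinch}
Fix $\lambda\ge g-1$. For $r\le r_0$ and $0<x<2\pi$ we have $|I_\lambda|\le\mathrm{const}\cdot S^h$. Moreover, $I_\lambda/S^h\to1$ as $x\to0$, locally uniformly in $r>0$.
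\end{prop}

\begin{proof}
Use the contour $t\pm i\min(t-a,r)$, $t\ge a$, where $a=x-\frac12\min(x,r)$. On it $\Re y\ge0$, so $|e^{-\lambda ky}|\le|e^{-(g-1)ky}|$ and Lemma~\ref{size} applies.

If $x\ge r$, the contour stays at distance at least $\mathrm{const}\cdot r$ from the singularities, and we get the bound $\mathrm{const}\cdot k^{2h}e^{-2hkx}$. If $x<r$, the integrand together with its prefactor is at most
\[
\mathrm{const}\cdot k^{3g/2}(kx)^{g/2}\min(1,k|\zeta|)^{-2g}e^{-2hk\Re y},
\]
whose integral is $O(x^{-2h})$. Rescaling $\zeta$ by $x$, dominated convergence gives
\[
x^{2h}I_\lambda\to\frac K{2\pi}\int_\R\Big(\frac14+t^2\Big)^{-g}dt=1.\qedhere
\]
\end{proof}

\section{Identification of the partition functions}\label{S5}

\subsection{The Feynman--Kac representation}\label{sub:FK}
This subsection is essentially contained in \cite{Lawler,Zhan15,Zhan12}. We give a proof that covers both cases in the form we need.

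The target is $z=q+ir$ in the crossing case, and $z=q\in(p,p+2\pi)$ in the chordal case. Accordingly, let $\phi=\tanh$ and $H_\bullet=H_I$, or $\phi=\coth$ and $H_\bullet=H$. Put $\phi_j=\phi(k(x+2\pi j))$. By \eqref{prod}, with symmetric summation,
\begin{equation}\label{Hsum}
H_\bullet(x)=2k\sum_{j\in\Z}\phi_j-\frac xr .
\end{equation}
Define
\[
A(r,x)=k^2\sum_{j\ne0}(\coth2\pi kj-\phi_j)^2,\qquad \Sigma=k^2\sum_{j\ne0}\sinh^{-2}2\pi kj.
\]
From \eqref{Hsum} and $\phi_0\phi_j=1-(\phi_j-\phi_0)\coth2\pi kj$ we obtain
\[
\Big(-\pa_r+\frac\kappa2\pa_x^2+H_\bullet\pa_x+hH_\bullet'\Big)S^h=h\Big(\frac1r+(2-\kappa)k^2+2\Sigma-2A\Big)S^h .
\]
Also $\pa_r\log\Pi=-\Sigma$, $b=k^2-\frac3{2r}-3\Sigma$ and $2h+c=3h(\kappa-2)$. Hence $U=\Pi^cS^h$ satisfies the one-curve null-vector equation with $C(r)$ replaced by $C(r)+2hA$.

Write $s=r-t$. Let $F_t:\S_r\setminus(\gamma[0,t]+2\pi\Z)\to\S_s$ be the annulus Loewner maps, so that $\pa_tF_t=H(s,F_t-\xi_t)$. Under the law $\P^0$ of $\xi_t=p+\sqrt\kappa B_t$, the trace $\gamma$ is simple for $t<r$ \cite{Zhan15}. Put $X_t=\Re F_t(z)-\xi_t$. By It\^o's formula,
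\[
\exp\Big(\int_0^t(C+2hA)\Big)\,F_t'(z)^h\,U(s,X_t)
\]
is a $\P^0$-local martingale. Let $\P^*$ be the law obtained by weighting with it. Under $\P^*$,
\begin{equation}\label{drift}
dX_t=-\sqrt\kappa\,dB_t+\big(H_\bullet(s,X_t)-(6-\kappa)k\,\phi(kX_t)\big)dt,\qquad k=\frac\pi{2s}.
\end{equation}

In the crossing case we run the process until $t_*=r$. In the chordal case, let $t_*$ be the time at which $X$ hits $0$. There the drift is at most $-X_t/s$ by \eqref{Hsum}, so $t_*<r$ by comparison with a Brownian bridge. Near $2\pi$ we compare with a Bessel process of dimension $1+g\ge2$, so $X$ does not reach $2\pi$. Define
\[
w_t=\Big(\frac{\Pi(r)}{\Pi(r-t)}\Big)^c\exp\Big(-2h\int_0^tA(r-t',X_{t'})\,dt'\Big).
\]
This process is bounded and has a limit $w_*$ at $t_*$. In the chordal case $w_*>0$.

If $G$ solves \eqref{BPZ} and $(p,q)=(p_1,q_1)$, then taking a quotient of two $\P^0$-local martingales shows that
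\begin{equation}\label{M}
M_t=w_t\,\frac{G\big(s;\xi_t,F_t(p_2),\dots;\Re F_t(q_1+ir),\dots\big)}{S(s,X_t)^h}\prod_{j=2}^n\big(F_t'(p_j)F_t'(q_j+ir)\big)^h
\end{equation}
is a $\P^*$-local martingale. The same holds for $w_tG/S^h$ when $G$ solves \eqref{BPZch}.

Let $E$ be the event that $\gamma$ ends at $z$ at time $t_*$ and is a simple curve in some test domain. We will use the following fact about crossing curves $\gamma\in E$.

\smallskip
\noindent$(*)$ \emph{Let $\Gamma$ join the two boundary lines and avoid $\gamma+2\pi\Z$, or let $\Gamma=\gamma[t,r]\pm2\pi$. Then the distance between $\Re F_t(\Gamma)$ and $\Re F_t(\gamma[t,r])$, divided by $s$, tends to $\infty$ as $t\to r$.}
\smallskip

Indeed, $\gamma[t,r]$ shrinks to $z$, so its extremal distance from $\Gamma$ tends to $\infty$. On the other hand, two crossings of $\S_s$ at distance $O(s)$ have bounded extremal distance.

\begin{prop}\label{FK}
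We have $d\mu(p,z)=S(r,q-p)^h\,w_*\bfs 1_E\,d\P^*$. Moreover, $w_*=0$ holds $\P^*$-almost surely outside $E$.
\end{prop}

\begin{proof}
Let $D$ be a test domain and $D_t=F_t(D\setminus\gamma[0,t])$. Map $(D,z)$ onto the half-plane with $z\mapsto\infty$, and let $\varphi_t$ be the map from $D_t$ onto the half-plane induced by the chordal Loewner flow. Let $\mathcal S_t$ be its Schwarzian derivative at $\xi_t$. We repeat the computation of \cite[\S5]{LSW} with $2/\zeta$ replaced by $H(\zeta)=2/\zeta+\frac23b\zeta+O(\zeta^3)$. It shows that
\[
\varphi_t'(\xi_t)^h\exp\int_0^t\Big(\frac{2h}3b-\frac c6\mathcal S\Big)
\]
is a $\P^0$-local martingale, and that weighting by it gives chordal SLE in $D$.

By the decomposition of loops into bubbles \cite{LW}, the derivative of $m_t=m(\gamma[0,t],\CC_r\setminus D)$ is twice the diagonal value at $\xi_t$ of $\PP_{\CC_s}-\PP_{D_t}$. As $\PP_{\CC_s}=-\frac12H'-\frac1{2s}$, this derivative is $-\frac13\mathcal S-\frac23b-\frac1s$. So on initial segments $\mu_D$ has density $e^{\int C+cm_t/2}\big(F_t'(z)\PP_{D_t}\big)^h$ with respect to $\P^0$. With respect to $\P^*$ its density is therefore
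\[
S(r,q-p)^h\,w_t\,e^{cm_t/2}\Big(\frac{\PP_{D_t}(\xi_t,F_t(z))}{S(s,X_t)}\Big)^h .
\]
Along a curve of $E$ in $D$ the last factor tends to $1$. This follows from $(*)$ in the crossing case, and from $X_t\to0$ in the chordal case. The densities thus have a finite limit $\mu_D$-almost everywhere, so $\mu_D\ll\P^*$ with this limit as density. By \eqref{def}, the first assertion follows.

For the second, consider two situations.
\begin{itemize}
\item In the crossing case, let $|X_t|\le\frac18$ and $s\to0$. Take for $D$ the rectangle $|\Re\zeta-\xi_t|<1$ in $\S_s$.
\item In the chordal case, let $X_t\to0$ with $s$ bounded below. Take for $D$ the half-disc of radius $X_t^{1/2}$ about $\xi_t$.
\end{itemize}
The curves that stay within horizontal distance $\frac12$, respectively within distance $X_t^{3/4}$, of $\xi_t$ have $\mu_D$-mass $(1-o(1))S^h$. On them the density found above is at most $(1+o(1))S^h$. By the Markov property, the conditional probability of $E$ tends to $1$ in both situations. L\'evy's zero-one law now settles the chordal case.

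In the crossing case it remains to show that $\int A<\infty$ implies $\liminf_{t\to r}|X_t|=0$. Otherwise we may assume that $X_t>\delta>0$ eventually. For $x\ge2\pi$ we have $A\ge k^2$, while the drift in \eqref{drift} is $O(k)$. So the times with $X_t\ge2\pi$ contribute finitely both to the integral of the drift and to $\int dt/s$. For $\delta\le x\le2\pi$, the sum in \eqref{Hsum} is at most $2+o(1)$, and at most $1+o(1)$ if $x\le3\pi/2$. As $6-\kappa\ge2$, the drift there is at most $-\mathrm{const}/s$. Hence $X_t\to-\infty$, a contradiction.
\end{proof}

\subsection{The chordal case}

\begin{proof}[Proof of Theorem~\ref{B}]
The integrand of $\varrho^mI_{\lambda_m}$ is $Wu$, with charges $1,1,-2$ at $0,x,\zeta$ and
\[
u=\varrho^{(c-1)/24}\exp\big(-(y+2\pi\lambda_m/g)^2/2\kappa r\big).
\]
As in Lemma~\ref{stokes}, $\Psi_m$ solves \eqref{BPZch}. By Proposition~\ref{thinch}, $w_t\Psi_m/S^h$ is a bounded martingale, and its terminal value gives
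\[
\Psi_m(r,x)=S(r,x)^h\,\E^*\big[w_*\,\Pi(r-t_*)^{c-1}\varrho(r-t_*)^m\big]>0.
\]
Multiply by $a_m$ and sum over $m$. This is justified because $\varrho(r-t_*)\le\varrho(r)<1$. The sum is $S^h\E^*[w_*]$, which equals $Z^{\rm ch}$ by Proposition~\ref{FK}.
\end{proof}

\subsection{The crossing case}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $M$ be the local martingale \eqref{M} with $G=G_n$. By monotonicity of the Poisson kernel, $F_t'(p_j)F_t'(q_j+ir)S_j$, with $S_j$ evaluated at time $t$, is at most its initial value. So Proposition~\ref{thin}(a) gives $|M_t|\le\mathrm{const}\cdot w_t$. Thus $M$ is a bounded martingale, and by Proposition~\ref{FK} it tends to $0$ outside $E$.

On $E$ we have $\mathfrak d/s\to\infty$ by $(*)$. Proposition~\ref{thin}(b) then gives
\begin{equation}\label{end}
M_t=w_t\,G_{n-1}\big(s;F_t(p_2),\dots;\Re F_t(q_2+ir),\dots\big)\prod_{j=2}^n\big(F_t'(p_j)F_t'(q_j+ir)\big)^h+o(1).
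\end{equation}
For $n=1$ we conclude that $G_1=S^h\E^*[w_*]=Z_1$.

Next we claim that for every $l\ge1$, locally uniformly in $(\hat{\bfs p},\hat{\bfs q})$,
\begin{equation}\label{strip}
\lim_{s\to0}s^{2hl}Z_l(s;s\hat{\bfs p},s\hat{\bfs q})=Z_{\S_1}(\hat{\bfs p},\hat{\bfs q}).
\end{equation}
Use the test domain $(-1,1)\times(0,s)$. On curves in $|\Re\zeta|<\frac12$, the density of $\mu$ with respect to $\mu_{\S_s}$ tends to $1$ uniformly. These curves carry all but a fraction $o(1)$ of $\mu_{\S_s}$. The ratio of total masses $Z_1/S^h$ also tends to $1$, by the case $n=1$ and Proposition~\ref{thin}(b). So after rescaling, the two measures differ by $o(1)$ in total variation. The rescaled domain $D_\gamma$ increases to the part of $\S_1$ on the right of $\gamma$. Dominated convergence in \eqref{cascade} now gives \eqref{strip}. For a convergent sequence of marked points, couple the strip measures by automorphisms of $\S_1$ that tend to the identity; this gives local uniformity.

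Now let $n\ge2$ and assume $G_{n-1}=Z_{n-1}$. Fix $\gamma\in E$ and $z_0\in D_\gamma$, and put $f_t=(F_t-\Re F_t(z_0))/s$. Then $\Im f_t$ is the harmonic measure of the upper line in the slit strip. By the Beurling estimate it converges in $D_\gamma$ to the harmonic measure of the upper arc of $\pa D_\gamma$. Hence $f_t$ converges to a conformal map from $D_\gamma$ onto $\S_1$. By reflection, it converges together with its derivative at $p_j$ and $q_j+ir$ for $j\ge2$. From \eqref{end}, \eqref{strip} and conformal covariance we get $M_t\to w_*Z_{D_\gamma}$. Therefore
\[
G_n=S_1^h\,\E^*\big[w_*Z_{D_\gamma};E\big]=Z_n
\]
by Proposition~\ref{FK} and \eqref{cascade}.
\end{proof}

\section{Wide annuli}\label{S6}

As $r\to\infty$, uniformly for bounded $\Im z$,
\[
\theta(z)=2\sin\tfrac z2\,(1+O(e^{-2r})),\qquad\theta_I(z)=e^{r/4}(1+O(e^{-r})).
\]
By Proposition~\ref{flip} we may compute $T[u]$ with a single node per period, in a gap of length at least $2\pi/n$, and with $\ve\le1$. On this contour
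\begin{equation}\label{Winf}
W=e^{-n^2gr/8}\Delta(\bfs p)\Delta(\bfs q)\,W_\infty\,(1+O(e^{-r})).
\end{equation}
Here $W_\infty$ is $\prod_{i<j}\theta(\zeta_j-\zeta_i)^{2g}\prod_j\omega_j(\zeta_j)$ with $\theta(z)$ replaced by $2\sin\frac z2$. It is bounded uniformly in $\bfs p$. For $\Im\nu>0$, let $\mathcal J(\nu)$ be the integral \eqref{T} with $Wu$ replaced by $W_\infty e^{2i\nu\sum(\zeta_j-p_j)}$.

\begin{lem}\label{morris}
The integral $\mathcal J(\nu)$ does not depend on $\bfs p$, and
\[
\mathcal J(\nu)=-\frac{i^{n+1}e^{-2\pi i\nu}}{2\pi\,\Gamma(g)^n}\cdot\frac{\Gamma(\frac{ng}2+2\nu)\,\Gamma(\frac{ng}2-2\nu)}{\prod_{j=1}^{n-1}\big(2\nu+g(j-\frac n2)\big)} .
\]
\end{lem}

\begin{proof}
The single-node representations show that $\mathcal J$ is smooth on the closed simplex of configurations $\bfs p$ modulo translation.

Apply Lemma~\ref{null} with $u=e^{i\nu y-\kappa\nu^2r/2}$ in two ways: to $T[u]$, and to the unscreened system with charges $1$ at $\bfs p$ and $-1$ at $\bfs q$, where we take $u(r,-y)$. Multiply both functions by $e^{(\kappa\nu^2/2+n^2g/8)r}$ and let $r\to\infty$. We find that $\Delta(\bfs p)e^{i\nu\sum p_j}$ and its product with $\mathcal J$ solve the same limiting equation at each $p_j$. Hence
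\[
\frac\kappa2\pa_j^2\mathcal J+\kappa(\pa_j\log\Delta+i\nu)\,\pa_j\mathcal J+\sum_{l\ne j}\cot\frac{p_l-p_j}2\,\pa_l\mathcal J=0.
\]
Summing over $j$ and using translation invariance, we get $\operatorname{div}(\Delta^4\nabla\mathcal J)=0$. Since $\Delta$ vanishes on the boundary of the simplex, integration by parts shows that $\mathcal J$ is constant.

We evaluate it at $\bfs p=0$ for $g<1/n$, by flattening the contour. Write $t_j=x_{j+d}$, where $d\ge0$ and $0<x_1<\dots<x_n<2\pi$ is extended periodically. Then $\sum t_j=\sum x_j+2\pi d$ and $\{m_j^p\}=\{d+1,\dots,d+n\}$. By the $q$-binomial theorem,
\[
\sum_{d\ge0}e^{4\pi i\nu d}\prod_{j=1}^n\sin\pi g(d+j)=\frac{\prod_{j=1}^n\sin\pi gj}{\prod_{j=0}^n\big(1-e^{4\pi i\nu+i\pi g(n-2j)}\big)}.
\]
By the Morris integral (see \cite{FW}),
\begin{multline*}
\int_{[0,2\pi]^n}\prod_j\frac{e^{2i\nu(x_j-\pi)}}{(2\sin\frac{x_j}2)^{ng}}\prod_{i<j}\Big|2\sin\frac{x_j-x_i}2\Big|^{2g}\frac{d\bfs x}{(2\pi)^n}\\
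=\prod_{j=0}^{n-1}\frac{\Gamma(1-(n-j)g)\,\Gamma(1+(j+1)g)}{\Gamma(1+g)\prod_\pm\Gamma(1+g(j-\frac n2)\pm2\nu)}.
\end{multline*}
By Lemma~\ref{phase}(b), $\mathcal J$ is the product of these two expressions and $2^ne^{2\pi in\nu}/n!$. The reflection formula for $\Gamma$ reduces this to the stated value. Analytic continuation extends it to all $g>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
By reflection we may assume $Y\ge0$. The substitution $(\bfs p,\bfs q)\mapsto(-\bfs q,-\bfs p)$ preserves $Y$ and $\Delta(\bfs p)\Delta(\bfs q)$. On the contour $\Re y\ge Y-O(1)$, and
\[
\big|e^{-(y+\mu_\pm)^2/2\kappa r}\big|\le\mathrm{const}\cdot e^{-\Re y/\sqrt r}.
\]
So the error term in \eqref{Winf} contributes $O(\sqrt r\,e^{-r}e^{-Y/\sqrt r})$ to the integrals of these Gaussians. In the main term we insert
\[
e^{-(y+\mu_\pm)^2/2\kappa r}=\sqrt{\frac{\kappa r}{2\pi}}\int_{\Im\nu=r^{-1/2}}e^{i\nu(y+\mu_\pm)-\kappa\nu^2r/2}\,d\nu .
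\]
We have $\varrho^{1/24}\Pi=(r/\pi)^{1/2}e^{-r/12}(1+O(e^{-2r}))$ and $\alpha_n=n^2g/8-(1-c)/12$. Theorem~\ref{A} therefore gives
\[
\frac{Z_n}{(r/\pi)^{\frac{c-1}2}e^{-\alpha_nr}\Delta(\bfs p)\Delta(\bfs q)}=\sqrt{\frac{\kappa r}{2\pi}}\int_{\Im\nu=r^{-1/2}}c_n(\nu)\,e^{i\nu Y-\kappa\nu^2r/2}d\nu+O\big(\sqrt r\,e^{-r-Y/\sqrt r}\big).
\]
Here, by Lemma~\ref{morris} and the reflection formula,
\[
c_n(\nu)=K^n\mathcal J(\nu)\big(e^{i\nu\mu_-}-(-1)^ne^{i\nu\mu_+}\big)=g^{1-n}\Big(\frac{\Gamma(g)}{\Gamma(2g-1)}\Big)^n\prod_\pm\frac{\Gamma(\frac{ng}2\pm2\nu)}{\Gamma(\frac n2\pm\frac{2\nu}g)} .
\]
This function is even and holomorphic in $|\nu|<\frac14$, so $c_n(\nu)=C_n+O(|\nu|^2)$ near $0$. Its poles are real and simple, and on the line of integration it is bounded by $\sqrt r$ times a power of $1+|\nu|$. Replacing $c_n(\nu)$ by $C_n$ thus costs $O(r^{-1}e^{-Y/\sqrt r})$ and leaves $C_ne^{-Y^2/2\kappa r}$. This is the first formula. The second follows by summing over $Y+2\pi n\Z$.
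\end{proof}

\end{document}
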